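\documentclass[a4paper,10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}

\begin{document}

\title[Mean curvature flow for the Ising--Kac model]{Motion by mean
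curvature for the three-dimensional Ising--Kac model up to stretched
exponential scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  In this paper, we study the Glauber dynamics of the three-dimensional
  Ising model with an isotropic Kac potential of range $R$, at any positive
  temperature below the mean-field critical one. Its phase boundaries are
  known to move by mean curvature on length scales $L$ for which $L/R$ stays
  below a certain fixed power of $R$. We remove this restriction. For smooth
  potentials, we prove convergence to the level set flow on every polynomial
  scale, and for Gevrey potentials on all scales up to $\exp(R^{\alpha})$ with
  an explicit $\alpha>0$. The convergence is almost sure, holds past
  singularities and needs no preparation of the initial profile. In
  particular, droplets of these sizes obey the Lifshitz law with the predicted
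  constant. The proof combines a virial identity on the lattice with
  reversibility and an induction on scales.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to derive motion by mean curvature from a stochastic
Ising model on scales where curvature is a far weaker effect than the noise.
Below the critical temperature, a ferromagnet separates into regions of
opposite magnetization. Lifshitz \cite{Lifshitz} predicted that under a
non-conservative dynamics their boundaries move with a velocity proportional
to the mean curvature, so that a droplet of size $L$ lives for a time of order
$L^2$. A precise version of this prediction for lattice models was formulated
by Spohn \cite{Spohn}.

For short-range interactions, curvature flow has been derived for effective
interface models \cite{FunakiSpohn} and for the planar Ising model at zero
temperature \cite{LST}. At zero temperature in three dimensions, the lifetime
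of a droplet was determined up to logarithmic factors in \cite{CMST}. Positive
temperatures are harder, and polynomial mixing with plus boundary conditions in
the plane has been obtained only recently \cite{GangulyGheissari}.

The classical positive temperature results concern Kac potentials, where each
spin interacts weakly with all spins within a large distance $R$. As
$R\to\infty$, the local magnetization solves the mean-field equation
\begin{align}\label{eq:meanfield}
  \partial_t m=-m+\tanh(\beta J*m),
\end{align}
in which lengths are measured in units of $R$. The fronts of
\eqref{eq:meanfield} move by mean curvature after a diffusive rescaling by a
large factor $\lambda=L/R$, see \cite{DOPT93}. De Masi, Orlandi, Presutti and
Triolo \cite{DOPT94} combined the two limits for a logarithmically growing
$\lambda$, as long as the flow is smooth. Katsoulakis and Souganidis
\cite{KS95}, whose work is the closest to ours, proved that there is an
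exponent $\rho^*>0$ such that the spin system converges to the level set flow
for all times if $1\ll\lambda\ll R^{\rho^*}$. Anisotropic potentials are
treated in \cite{KS97} and large deviations in \cite{BBP}. For related particle
systems, we refer to \cite{FunakiTsunoda, HuangDurrett}.

The derivations in \cite{DOPT94, KS95} regard the spin system as a perturbation
of \eqref{eq:meanfield}, and this limits the size of $\lambda$. Curvature moves
the front with a speed of order $1/\lambda$. The local magnetization fluctuates
by $R^{-3/2}$, which through the nonlinearity produces drift terms of order
$R^{-3}$. For larger $\lambda$, one has to show that such terms cancel to all
orders, and that the lattice does not pin the front.

We prove this in three dimensions. Our main result, Theorem~\ref{thm:main},
gives convergence to the level set flow for $R^{1+\eps_0}\le L\le R^K$ with
arbitrary $\eps_0>0$ and $K$ if $J$ is smooth. It holds for
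$R^{1+\eps_0}\le L\le\exp(R^\alpha)$ if $J$ is of Gevrey class. We do not treat
the limit $L\to\infty$ at fixed $R$, where the motion is expected to be
anisotropic.

The cancellation comes from a virial identity, which holds on the lattice up
to an extremely small error. It writes the drift of an almost flat front as the
sum of a stress term that carries two derivatives of the test function and a
term whose time integral is small by reversibility. The stress is the one of
Irving and Kirkwood \cite{IrvingKirkwood}, and the use of Euclidean symmetry to
constrain an interface is familiar in physics \cite{WallaceZia}. Removing fast
terms by time averaging is the idea of the Boltzmann--Gibbs principle and the
Kipnis--Varadhan estimate, compare \cite{KipnisLandim, KipnisVaradhan}. This
step requires that the interface is flat in equilibrium, which we deduce from
the dynamical result on a smaller scale. The passage from local barriers to
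the level set flow follows the geometric approach of Barles and Souganidis
\cite{BarlesSouganidis}.

The remaining sections are arranged as follows. Section~\ref{sec:setting}
contains the model and our assumptions, and Section~\ref{sec:apriori} the basic
a priori bounds. The virial identity is proved in Section~\ref{sec:virial}. We
use it in Section~\ref{sec:flat} to construct almost flat random interfaces
with a prescribed motion. These serve as comparison processes in
Section~\ref{sec:conv}, where we prove stability and convergence. Two auxiliary
estimates are placed in Appendix~\ref{sec:appendix}.

\section{Setting}\label{sec:setting}

We begin with the requirements on the interaction and on the scales.

\begin{assumption}\label{ass:J}
  Let $\beta>1$. Let $J\in C^\infty(\R^3)$ be radial, non-increasing in $|x|$,
  positive for $|x|<1$ and zero otherwise, with $\int J=1$.
\end{assumption}

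\begin{assumption}\label{ass:L}
  For $R\in\mathbb{N}$, let $L=L(R)\in\mathbb{N}$ satisfy $L\ge R^{1+\eps_0}$
  for some $\eps_0>0$, and let one of the following conditions hold.
  \begin{enumerate}
    \item[(a)] There is a $K$ such that $L\le R^K$. In this case, we put
    $\alpha=\frac1{1800}$.
    \item[(b)] There are $C$ and $\gamma>1$ such that
    $|\nabla^jJ|\le C^{j+1}(j!)^\gamma$ for all $j$, and $L\le\exp(R^\alpha)$
    with $\alpha=\min\{\frac1{1800},\frac1{3\gamma}\}$.
  \end{enumerate}
\end{assumption}

The standard mollifier fulfills the bound in (b) with $\gamma=2$. We have not
tried to optimize any exponent.

Lengths are measured in units of the range. Thus the spins $\sigma_x$ sit on
the lattice $R^{-1}\Z^3$, and we put $N=R^3$ and $\lambda=L/R$. A configuration
is identified with the measure $N^{-1}\sum_x\sigma_x\delta_x$. We write
\begin{align*}
  H(x)=\beta J*\sigma(x),\qquad H_x=H(x)-\iota\sigma_x,\qquad
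  \iota=\beta J(0)/N.
\end{align*}
The local field $H$ is a smooth function of $x\in\R^3$. For a site $x$, neither
$H_x$ nor $\nabla H(x)$ depends on $\sigma_x$, since $\nabla J(0)=0$.

Each site carries an independent Poisson clock of rate one on the time axis
$\R$, and each ring carries an independent mark $\zeta$ that is uniform on
$[-1,1]$. When the clock at $x$ rings at time $t$, we set
\begin{align}\label{eq:update}
  \sigma_x=1\quad\text{if }\zeta\le\tanh\big(H_x+f(t,x)\big),\qquad
  \sigma_x=-1\quad\text{otherwise}.
\end{align}
This is the heat-bath Glauber dynamics in the external field $f$. The model of
interest is the following one.

\begin{assumption}\label{ass:init}
  The dynamics \eqref{eq:update} runs with $f=0$ on the torus
  $\R^3/\lambda\Z^3$, which has $L^3$ sites. At time zero, the spins are
  independent with $\E\sigma_x=m_0(x/\lambda)$, where
  $m_0\colon\T^3\to[-1,1]$ is continuous and $\T^3=\R^3/\Z^3$.
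\end{assumption}

A \emph{frame} is a Cartesian coordinate system $x=(y,z)\in\R^2\times\R$ with
arbitrary origin and orientation. Its unit vector in the $z$-direction is
called $n$. Let $m_\beta>0$ solve $m_\beta=\tanh(\beta m_\beta)$ and put
$u_\beta=\beta m_\beta$. As $\beta\tanh'(u_\beta)<1$, we can fix
$0<u_1<u_0<u_\beta$ with $\kappa:=\beta\tanh'(u_1)<1$.

We need two known facts on planar fronts, see \cite{DGP, DOPTstab} and
\cite[Chapter~8]{Presutti}. First, there is a smooth odd function $q=q(z)$, the
instanton, with
\begin{align*}
  q=\tanh u,\quad u:=\beta J*q,\quad q'>0,\quad
  |q-m_\beta\sgn z|+|q'|+|q''|\le Ce^{-c|z|}.
\end{align*}
Second, the linearized operator $\cL w=\beta J*((1-q^2)w)-w$, which satisfies
$\cL u'=0$, has a spectral gap on bounded continuous functions of $z$ alone:
\begin{align}\label{eq:gap}
  \Big\|e^{t\cL}w-\frac{u'}{I}\int wq'\dd z\Big\|_\infty
  \le Ce^{-ct}\|w\|_\infty,\qquad I=\int q'u'\dd z.
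\end{align}
In the references, this is stated for the conjugate operator
$w\mapsto(1-q^2)\beta J*w-w$. We define
\begin{align}\label{eq:theta}
  k(z)=\frac\beta2\int J(y,z')\,y_1^2\,q'(z-z')\dd y\dd z',\qquad
  \theta=\frac1I\int q'k\dd z,\qquad \mu=\frac{2m_\beta}{I}.
\end{align}
Here $\theta$ is the transport coefficient of \cite{DOPT93, KS95}. We have
$q'\ge cJ*q'\ge c^3J*J*J*q'$ and $q'\le\beta J*q'$, so the values of $q'$ at
distance at most one are comparable. Hence $k\ge c_1u'$ for some $c_1>0$. For
$\varphi=\varphi(y)$, Taylor's formula and the symmetry of $J$ give
\begin{align}\label{eq:taylor}
  \cL(\varphi u')=\beta J*(\varphi q')-\varphi u'
  =k\Delta\varphi
  +O\Big(e^{-c|z|}\sup_{|y'-y|\le1}|\nabla^3\varphi(y')|\Big).
\end{align}

Throughout, $R$ is large. All small parameters are powers of
$W=\min\{R^{3\alpha},\lambda^{1/250}\}$:
\begin{align*}
  a=W^{-140},\quad s=aW^8,\quad \eta=aW^{-3},\quad \eta_0=aW^{-17},\quad
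  \delta=a^2.
\end{align*}
By Assumption~\ref{ass:L}, $W$ is at least a positive power of $R$, and
\begin{align}\label{eq:logL}
  \log L\le W^{1/3},\qquad \delta\ge R^{-1/2},\qquad N\ge W^{1800}.
\end{align}
A quantity, or an event, is \emph{negligible} if its size, or its probability,
is at most $Ce^{-cW}$. By \eqref{eq:logL}, this property survives
multiplication by any fixed power of $L$. Constants never depend on $R$, on the
frame or on the scale $\ell$ introduced below.

Finally, we specify the auxiliary dynamics that occur in the proofs. A
\emph{process} follows \eqref{eq:update} at the sites of a \emph{free region}
$D$, for a time of at most $L^4$ and from any initial state that is independent
of the later rings and marks. The field $f$ is predictable, and $|f|\le f_0$
for a constant $f_0\le aW^{-100}$. We put $\eps=\delta+f_0$. The free region is
either the whole torus or a \emph{cone} $\{|y|+|z|<\rho\}\subset\R^3$ of radius
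$\rho\le L$. In the second case, the spins outside $D$ are frozen at the values
$q(z+b)$, where $b$ is called the \emph{offset}. For $f=0$, a process is
reversible with respect to the Gibbs measure
\begin{align*}
  \pi(\sigma)\propto\exp\Big(\frac{\beta}{N}\sum_{\{x,x'\}}
  J(x-x')\sigma_x\sigma_{x'}\Big),
\end{align*}
where the sum runs over the pairs of distinct sites that meet $D$.

\section{A priori bounds}\label{sec:apriori}

In this section, we first compare a process with the mean-field equation and
describe the bulk phases. We then show how inequalities between local fields
turn into exact inequalities between spins. For a signed measure $m$, let
$\|m\|_x$ be the supremum of $\langle m,\psi\rangle$ over all $\psi\in C^1$
that are supported in the ball $B(x,2)$ and satisfy $|\psi|,|\nabla\psi|\le1$.

\begin{lemma}\label{lem:noise}
  For a process started at time $0$, let $M=\tanh H$ on $D$ and $M=q(z+b)$
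  outside $D$. Put
  \begin{align*}
    \tilde\sigma(t)=e^{-t}\sigma(0)+\int_0^te^{-(t-t')}M(t')\dd t',\qquad
    \tilde H=\beta J*\tilde\sigma.
  \end{align*}
  Outside a negligible event, $\|\sigma(t)-\tilde\sigma(t)\|_x\le C\eps$ for
  all $t$ and $x$. In particular,
  \begin{align}\label{eq:Htilde}
    |H-\tilde H|\le C\eps,\qquad \partial_t\tilde H=-\tilde H+\beta J*M.
  \end{align}
\end{lemma}

\begin{proof}
  Divide space into cubes of side comparable to $\delta$. For such a cube, let
  $X_t$ be $(N\delta^3)^{-1}$ times the sum over its free sites of
  \begin{align*}
    \sigma_x(t)-e^{-t}\sigma_x(0)-\int_0^te^{-(t-t')}\tanh(H_x+f)\dd t'.
  \end{align*}
  For every integer $j$, $e^{t-j}X_t$ is a martingale on $[0,j+1]$. Its jumps
  and its predictable quadratic variation are at most $C/(N\delta^3)$.
  Bernstein's inequality for martingales gives
  $\P(\sup_{[j,j+1]}|X_t|>\delta)\le2\exp(-cN\delta^5)$, and
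  $N\delta^5\ge R^{1/2}\ge W$. We take a union bound over $j$ and over the
  cubes that meet $D$. Replacing a test function by a constant on each cube
  costs $C\delta$. Replacing $\tanh(H_x+f)$ by $M$, and sums by integrals,
  costs $C(f_0+1/R)$.
\end{proof}

From now on, we discard the exceptional event of Lemma~\ref{lem:noise} for
every process under consideration.

\begin{lemma}\label{lem:bulk}
  For a process started at time $0$, the following statements hold.
  \begin{enumerate}
    \item[(i)] We have $|H|\le u_\beta+C\eps$ for $t\ge W$.
    \item[(ii)] Let $c_0>0$ be fixed. If $B(x,W^4)\subset D$ and
    $H(t_0,\cdot)\ge c_0$ on this ball, then $H(t,x)\ge u_\beta-C\eps$ for
    $t_0+W\le t\le t_0+2W^3$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\psi_\pm'=-\psi_\pm+\beta\tanh\psi_\pm\pm C_1\eps$ with a large $C_1$,
  and with $\psi_+(0)=2\beta$ and $\psi_-(t_0)=c_0/2$. Both functions are
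  $u_\beta+O(\eps)$ after time $W$. Since $\psi_+>u_\beta$, the comparison
  principle for \eqref{eq:Htilde} gives $|\tilde H|\le\psi_+$. This is (i).

  For (ii), the bounded function $E=(\psi_--\tilde H)_+$ vanishes on the ball
  at time $t_0$, and $\partial_tE\le\beta J*E$ on $B(x,W^4-1)$. Iterating this
  $j=\lfloor W^4\rfloor-2$ times gives $E(t,x)\le C(2\beta W^3)^j/j!$, which is
  negligible.
\end{proof}

Let $\sigma$ and $\sigma'$ be two processes with local fields $H$ and $H'$. We
call a site \emph{safe} at time $t$ if at least one of the inequalities
\begin{align*}
  H'\le H-2\iota,\qquad H\ge u_0,\qquad H'\le-u_0
\end{align*}
holds there.

\begin{lemma}\label{lem:order}
  Let $V$ be a set on which both processes are free and use the same clocks
  and marks. Let $f'\le f$ on $\Sigma=[t_0,t_1]\times V$, and put
  \begin{align*}
    \Sigma^\circ=\{(t,x)\in\Sigma: t\ge t_0+W/2,\ \dist(x,V^c)\ge W/2\}.
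  \end{align*}
  Outside a negligible event, the following holds for every $t_2\le t_1$. If
  all sites in $\Sigma\setminus\Sigma^\circ$ are safe for $t<t_2$, then
  $\sigma'\le\sigma$ on $\Sigma^\circ\cap\{t\le t_2\}$.
\end{lemma}

\begin{proof}
  Let $T_1$ be the first time at which a site in $\Sigma\setminus\Sigma^\circ$
  is not safe, and $T_2$ the first time at which $\sigma'_x>\sigma_x$ at a site
  in $\Sigma^\circ$. Put
  $\omega_x(t)=\P(\sigma_x'(t)>\sigma_x(t),\,t<T_1\wedge T_2)$ for $x\in V$,
  and $\omega_x=1$ otherwise. An update at $x$ results in $\sigma_x'>\sigma_x$
  with probability at most $\frac12(H_x'-H_x)_+$. At a safe site, this bound
  improves by the factor $\kappa/\beta$. Hence $\omega=0$ on $\Sigma^\circ$ and
  \begin{align*}
    \partial_t\omega_x\le-\omega_x+\frac\kappa N\sum_{x'}J(x-x')\omega_{x'}
    \quad\text{on }\Sigma\setminus\Sigma^\circ.
  \end{align*}
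  As $\kappa<1$, the function $e^{-c(t-t_0)}+e^{-c\dist(x,V^c)}$ is a
  supersolution for small $c$, and it therefore dominates $\omega$.

  Suppose that $T_2\le T_1\wedge t_1$. Then a wrongly ordered pair of spins is
  either present just before time $t_0+W/2$ at a site of $\Sigma^\circ$, or it
  is created later at such a site. The expected rate of creation is at most
  $\beta N^{-1}\sum_{x'}J(x-x')\omega_{x'}$. By the bound on $\omega$, both
  events are negligible.
\end{proof}

\section{A virial identity}\label{sec:virial}

We now establish the cancellation on which the paper rests. Fix a frame and a
length $r$ with $W^{55}\le r\le L^{1/2}$, and put $\rho=Wr$. Let $G_t$ be the
heat kernel of $\theta\Delta$ on $\R^2$. We use the test functions and vector
fields
\begin{align}\label{eq:test}
  \varphi(y)=\chi_0(y/\rho)\,G_t(y-\bar y),\qquad
  \xi(y,z)=\chi(z/W)\big(-z\nabla\varphi(y),\varphi(y)\big),
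\end{align}
where $1\le t\le3r^2$ and $|\bar y|\le3r$. The cut-off $\chi_0$ equals one on
$B(0,\frac14)$ and vanishes outside $B(0,\frac12)$. The even cut-off $\chi$
equals one on $[-5,5]$ and vanishes outside $[-6,6]$. Both are smooth, and of
Gevrey order $\gamma$ in case (b). We note that
\begin{align}\label{eq:phinorm}
  [\varphi]_j:=\int\sup_{|y'-y|\le5}
  \big(|\nabla^j\varphi|+|\nabla^{j+1}\varphi|\big)(y')\dd y\le C_jt^{-j/2}.
\end{align}
With a standard normal variable $\mathcal{N}$, let
$\Psi(v)=\E\log\cosh(v+\sqrt\iota\,\mathcal{N})$. The stress of a measure $m$
is
\begin{align*}
  S(m)=\frac\beta2\iint\big(\xi(x)-\xi(x')\big)\cdot\nabla J(x-x')\,
  m(\mathrm{d}x')\,m(\mathrm{d}x)+\int\Div\xi\;\Psi(\beta J*m)\dd x.
\end{align*}

\begin{lemma}\label{lem:virial}
  There is a function $\Gamma$, equal to $1+O(1/N)$ on bounded sets, such that
  \begin{align*}
    Y(\sigma):=\frac1N\sum_x\Gamma(H_x)\,\xi(x)\cdot\nabla H(x)\,
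    (\sigma_x-\tanh H_x)=S(\sigma)+O(L^{-10})
  \end{align*}
  for every configuration with values $\pm1$ on the support of $\xi$.
\end{lemma}

\begin{proof}
  The normal densities with variance $\iota$ and means $v-\iota$ and $v+\iota$
  have the ratio $e^{2(v-w)}$ at the point $w$. Since
  $(1+\tanh w)e^{-2w}=1-\tanh w$, it follows that
  $1+\Psi'(v-\iota)=e^{2v}(1-\Psi'(v+\iota))$. We may therefore define
  \begin{align*}
    \Gamma(v)=\frac{1-\Psi'(v+\iota)}{1-\tanh v}
    =\frac{1+\Psi'(v-\iota)}{1+\tanh v}.
  \end{align*}
  This is $1+O(1/N)$ because $\Psi'=\tanh+O(\iota)$. Checking the two values of
  $\sigma_x$, we find the exact relation
  $\Gamma(H_x)(\sigma_x-\tanh H_x)=\sigma_x-\Psi'(H(x))$. Thus
  \begin{align*}
    Y(\sigma)=\frac1N\sum_x\sigma_x\,\xi(x)\cdot\nabla H(x)-\frac1N\sum_xF(x),
    \qquad F=\xi\cdot\nabla\big(\Psi(H)\big).
  \end{align*}
  As $\nabla J$ is odd, the first sum is the double integral in $S(\sigma)$.
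  Integration by parts shows that $-\int F$ is the other term of $S(\sigma)$.
  By Poisson summation, the remaining error is at most
  $\sum_{j\in\Z^3\setminus\{0\}}|\hat F(2\pi Rj)|$.

  We have $|\nabla^jH|\le C\|\nabla^jJ\|_\infty$ for all configurations, and
  $\Psi'$ is holomorphic and bounded on $\{|\operatorname{Im}v|\le1\}$,
  uniformly in $N$. In case (a), the error is therefore smaller than any power
  of $1/R$. In case (b), we use that Gevrey bounds are preserved by products
  and by composition with analytic functions. This gives
  $\|\nabla^jF\|_{L^1}\le L^CC^j(j!)^\gamma$ for all $j$, so the error is at
  most $L^C\exp(-cR^{1/\gamma})$. This is negligible since $W\le R^{1/\gamma}$.
\end{proof}

Near the plane $z=0$, the field $\xi$ is a rigid motion up to second
derivatives of $\varphi$. This fails where $\chi$ is not constant. We remove
that contribution by subtracting the stress of a configuration $\tau$ in the
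plus phase.

\begin{lemma}\label{lem:stress}
  Let $\sigma$ and $\tau$ be configurations, and let $h=h(y)$ be continuous
  with $|h|\le Cs$. Assume for $|y|\le\rho/2+W$ and $|z|\le7W$ that
  \begin{align*}
    \|\sigma-q-hq'\|_x+\|\tau-m_\beta\|_x\le C\eta_0,\qquad
    \sigma_x=\sgn(z)\,\tau_x\quad\text{if }|z|\ge2W.
  \end{align*}
  Then
  \begin{align*}
    S(\sigma)-S(\tau)=-\theta I\int h\Delta\varphi\dd y
    +O\big(\eta_0W^2[\varphi]_2+s[\varphi]_3+e^{-cW}\big).
  \end{align*}
\end{lemma}

\begin{proof}
  We split $S=S^{\rm in}+S^{\rm out}$. To define $S^{\rm in}$, we insert into
  both $x$-integrals a smooth cut-off with bounded gradient that is one for
  $|z|\le3W$ and zero for $|z|\ge4W$. Each term of $S^{\rm out}$ is even in the
  spins and only involves spins on one side of the slab $|z|<2W$. Hence
  $S^{\rm out}(\sigma)=S^{\rm out}(\tau)$.

  If $\varphi$ is affine, the field $(-z\nabla\varphi,\varphi)$ has a constant
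  antisymmetric gradient. As $\nabla J(x-x')$ is parallel to $x-x'$, both
  kernels in $S$ vanish for such a field. We subtract from $\varphi$ its affine
  Taylor polynomial at $y$. This shows that near $x=(y,z)$, the kernels of
  $S^{\rm in}$ are bounded in $C^1$ by $CW$ times the local supremum of
  $|\nabla^2\varphi|+|\nabla^3\varphi|$.

  Let $S_0$ be the functional $S$ with $\log\cosh$ in place of $\Psi$, and
  split it in the same way. The kernel bound, the assumptions and the
  inequality $\iota+s^2\le\eta_0$ give
  \begin{align*}
    S^{\rm in}(\sigma)-S^{\rm in}(\tau)
    =S_0^{\rm in}(q)-S_0^{\rm in}(m_\beta)+DS_0^{\rm in}(q)[hq']
    +O(\eta_0W^2[\varphi]_2).
  \end{align*}
  On the right-hand side, we may replace $S_0^{\rm in}$ by $S_0$ at a
  negligible cost, because $q-m_\beta\sgn z$ and $q'$ are negligible for
  $|z|\ge2W$. For a function $m$, we have
  \begin{align*}
    S_0(m)=\int\xi\cdot\nabla(\beta J*m)\,\big(m-\tanh(\beta J*m)\big)\dd x.
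  \end{align*}
  Therefore $S_0(q)=S_0(m_\beta)=0$ and
  \begin{align*}
    DS_0(q)[hq']&=\int\chi(z/W)\varphi u'\,
    \big(hq'-(1-q^2)\beta J*(hq')\big)\dd x\\
    &=-\langle hq',\cL(\varphi u')\rangle+O(e^{-cW}).
  \end{align*}
  The claim follows from \eqref{eq:taylor} and \eqref{eq:theta}.
\end{proof}

\section{Almost flat interfaces}\label{sec:flat}

The induction on scales concerns the probability that a process crosses a
strict subsolution of the mean curvature flow. We first define this
probability. We then show that it controls flat interfaces in equilibrium, and
finally we set these interfaces in motion. In the following, $\ell$ denotes a
scale with $W^{250}\le\ell\le\lambda$, and $r=\sqrt{a\ell}\ge W^{55}$.

\begin{definition}\label{def:barrier}
  Let $A\ge1$, let $T\le\ell^3$ be an integer and let $U$ be a ball of radius
  at most $L$, embedded in the torus or in $\R^3$. A smooth function $d$ on
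  $Q=[0,T]\times\overline U$ is an \emph{$(\ell,A)$-barrier} if
  \begin{gather*}
    |\nabla d|\le A,\qquad \big||\nabla d|-1\big|\le A(1+|d|)/\ell,\\
    \ell\big(|\partial_td|+|\nabla^2d|\big)
    +\ell^2\big(|\partial_t\nabla d|+|\nabla^3d|\big)
    +\ell^3|\partial_t^2d|\le A,
  \end{gather*}
  and if on $\{|d|\le W\}$, with $\nu=\nabla d/|\nabla d|$,
  \begin{align*}
    \partial_td\le\theta\big(\Delta d-\nabla^2d(\nu,\nu)\big)-\frac1{A\ell}.
  \end{align*}
  A process that runs during $[0,T]$ is \emph{compatible} with $d$ if
  $f_0\le1/(W\ell)$ and if, in the case of a cone, $|\nabla d-n|\le\frac1{10}$
  and $d\le z+b-6a$ on $Q$. It \emph{crosses} $d$ if
  \begin{align}\label{eq:layer}
    H>u(d+2a)-\eta\quad\text{on }\{(t,x)\in Q:t\le W^3\text{ or }
    \dist(x,U^c)\le2r\},
  \end{align}
  but $H\le u(d)-\eta$ at some point of $Q$. We denote by $p(\ell,A)$ the
  supremum of the crossing probabilities over all barriers and all compatible
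  processes.
\end{definition}

\begin{lemma}\label{lem:pin}
  There is a constant $A_0$ with the following property. Consider a process
  started at time $0$ in a cone with $W^2a\ell\le\rho^2\le W^7a\ell$,
  $|b|\le2\rho$ and $f_0\le1/(W\ell)$. Outside an event of probability
  $L^4p(\ell,A_0)+Ce^{-cW}$, we have
  \begin{align*}
    |H(t,x)-u(z+b)|\le C\rho^2/\ell\quad\text{for }x\in\R^3,\
    \ell^2\le t\le L^3.
  \end{align*}
\end{lemma}

\begin{proof}
  Put $U=B(0,2\rho)$, $T=\lceil6\rho\ell/\theta\rceil$ and
  \begin{align*}
    d=z+b-6a+\frac{|y|^2-4\rho^2+\theta(t-T)}{\ell}.
  \end{align*}
  Since $\rho^2\le\ell$, this is an $(\ell,A_0)$-barrier for a constant $A_0$
  that depends only on $\theta$. The process is compatible with it, and
  $T\le\ell^2-W$. We shift the barrier in time so that it ends at an integer
  $j\ge\ell^2$.

  During its first $W^3$ units of time, we have $d\le-\rho$, and
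  \eqref{eq:layer} follows from Lemma~\ref{lem:bulk}~(i). For $|x|\ge\rho+1$,
  only frozen spins contribute to $H$, so that $H=u(z+b)+O(\delta)$. This gives
  the rest of \eqref{eq:layer} and the claim outside $U$. If the barrier is not
  crossed, then $H\ge u(z+b)-C\rho^2/\ell$ on $[j-1,j]\times U$. The upper
  bound follows in the same way after reversing the signs of $\sigma$, $z$,
  $b$, $f$ and the marks. We conclude by a union bound over $j$.
\end{proof}

From now on, $\rho=Wr$. For a process in the cone of radius $\rho$ with offset
zero, we define the height function
\begin{align*}
  h(t,y)=\frac1I\int_{-W}^W\big(H(t,y,z)-u(z)\big)q'(z)\dd z.
\end{align*}
The next lemma shows that a process close to the instanton is locally much
closer to a translate of it.

\begin{lemma}\label{lem:shape}
  If $|H-u|\le s$ on $[t-W^{53},t]\times\R^3$, then at time $t$, for
  $|y|,|y'|\le2\rho/3$ and $|z|\le9W$,
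  \begin{align*}
    |H-u-hu'|+\|\sigma-q-hq'\|_x\le C\eta_0,\qquad
    |h(y)-h(y')|\le C\eta_0(1+|y-y'|).
  \end{align*}
\end{lemma}

\begin{proof}
  By \eqref{eq:Htilde}, $w=\tilde H-u$ solves $\partial_tw=\cL w+O(s^2+\eps)$
  at distance more than one from $D^c$. Elsewhere the error is bounded. We
  apply Duhamel's formula from the time $t-W^{52}-2W$, at points with
  $|y|\le3\rho/4$ and $|z|\le10W$. These are at distance at least $W^{55}$ from
  $D^c$. By Lemma~\ref{lem:linear}~(i), the errors contribute at most
  $C(s^2+\eps)W^{52}\le\eta_0$.

  Since $sW^{-25}=\eta_0$, Lemma~\ref{lem:linear}~(ii) provides a function
  $\hat h(y)$ with $|\hat h|\le Cs$, $|\nabla\hat h|\le C\eta_0$ and
  $H=u+\hat hu'+O(\eta_0)$ throughout $[t-W,t]$. On this interval,
  $M=q+\hat hq'+O(\eta_0)$. By Lemma~\ref{lem:noise}, the same expansion holds
  for $\sigma(t)$ in the norms $\|\cdot\|_x$. Finally, the definition of $h$
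  gives $h(t,\cdot)=\hat h+O(\eta_0)$.
\end{proof}

We can now construct the comparison processes. We abbreviate
\begin{align*}
  p^-(\ell)=\begin{cases}
    0,&\ell\le W^{255},\\
    p(\ell/W,A_0)+p(\ell/W^5,A_0),&\ell>W^{255}.
  \end{cases}
\end{align*}

\begin{lemma}\label{lem:control}
  Fix a frame, and let $P$ be a smooth function on $[0,2r^2]\times\R^2$ that
  vanishes for $|y|\ge2r$ and satisfies
  $r^{2i+j}|\partial_t^i\nabla^jP|\le Wa$ for $2i+j\le3$. Then there is a
  process in the cone of radius $\rho$, driven by the given clocks and marks,
  with the following properties on the set
  $[r^2,2r^2]\times\{|y|\le2r,\,|z|\le W\}$. Its external field is
  $f=(\partial_tP-\theta\Delta P)/\mu$, and
  \begin{align*}
    |H-u(z+P)|\le\eta
  \end{align*}
  outside an event of probability $2L^4p^-(\ell)+Ce^{-cW}$.
\end{lemma}

\begin{proof}
  \emph{Step 1: Construction.}
  We take the offset zero. If $\ell\le W^{255}$, we start at time $-W^{53}$
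  from independent spins with means $q(z)$. Otherwise, we start at time
  $-2\ell^2$ from the Gibbs measure. The initial state is independent of
  everything else, and $f=0$ for $t\le0$.

  Let $h_0$ be $h(0,\cdot)$, truncated at the levels $\pm C_2W^3a$ for a large
  constant $C_2$ and set to zero for $|y|>\rho/2$. Let $\chi_1$ be smooth, zero
  on $[0,\frac12]$ and one on $[1,2]$. For $t\in[0,2r^2]$, we put
  \begin{gather*}
    \bar h=\big(1-\chi_1(t/r^2)\big)G_t*h_0+\chi_1(t/r^2)P,\\
    g=(\partial_t\bar h-\theta\Delta\bar h)/\mu,\qquad
    f=g\,\mathbf{1}_{\{|z|\le W\}}.
  \end{gather*}
  As $G_t*h_0$ solves the heat equation,
  $|g|+|\nabla g|\le CW^3a/r^2\le f_0:=W^4/\ell$. Moreover, $\bar h=P$ for
  $t\ge r^2$. We claim that, with the required probability,
  \begin{align}\label{eq:tube}
    |H(0,\cdot)-u|\le CW^3a,\qquad
    |H-u|\le s\quad\text{on }[-W^{53},2r^2]\times\R^3.
  \end{align}
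  For $\ell>W^{255}$, this is Lemma~\ref{lem:pin}. We apply it at the scale
  $\ell/W$ to the process without field, and at the scale $\ell/W^5$ to the
  process with field. For $\ell\le W^{255}$, Hoeffding's inequality gives
  $H=u+O(\delta)$ at the start. As long as $w=\tilde H-u$ is $O(s)$, we have
  $\partial_t|w|\le\cL|w|+C(s^2+\eps)$. By Lemma~\ref{lem:linear}~(i),
  $|w|\le C\delta+C(s^2+\eps)(t+W^{53})$. This implies \eqref{eq:tube}, since
  $r^2\le W^{115}$ in this case.

  We now work on the event \eqref{eq:tube}. There, $h_0=h(0,\cdot)$ for
  $|y|\le\rho/2$, and Lemma~\ref{lem:shape} applies for all $t\in[0,2r^2]$.

  \emph{Step 2: Weak formulation.}
  Fix $\bar t\in[r^2,2r^2]$ and $|\bar y|\le3r$. For $t\in[0,\bar t]$, let
  $\varphi$ and $\xi$ be given by \eqref{eq:test} with the kernel
  $G_{\bar t-t+W^{24}}$. Then $\partial_t\varphi+\theta\Delta\varphi$ is
  negligible, because $\rho=Wr$. By \eqref{eq:phinorm} and \eqref{eq:logL},
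  \begin{align}\label{eq:integrals}
    \begin{gathered}
      \int_0^{\bar t}\big([\varphi]_2+[\partial_t\varphi]_0\big)\dd t\le W,
      \qquad\int_0^{\bar t}[\varphi]_3\dd t\le CW^{-12},\\
      \int_0^{\bar t}\frac1N\sum_x|\xi(x)|^2\dd t\le W^4.
    \end{gathered}
  \end{align}
  For the last bound, we used that $\int G_t^2\dd y=C/t$ in the plane.

  We apply Dynkin's formula to $\langle\sigma-q,\xi\cdot\nabla u\rangle$, where
  $\xi\cdot\nabla u=\chi(z/W)\varphi u'$. By Lemma~\ref{lem:shape}, this
  quantity is $I\int\varphi h\dd y+O(\eta_0[\varphi]_0)$, and the same holds
  with $\partial_t\varphi$ in place of $\varphi$. The martingale has jumps
  $O(1/N)$ and predictable quadratic variation $O(W^4/N)$. It is therefore at
  most $\eta_0$ outside a negligible event. The updates produce the drift
  \begin{align*}
    \frac1N\sum_x\xi\cdot\nabla u\,\big(\tanh(H_x+f)-\sigma_x\big)
    =B+\mu I\int\varphi g\dd y+O(sf_0),
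  \end{align*}
  where $B$ denotes the same sum with $f=0$. In the next two steps, we prove
  that
  \begin{align}\label{eq:drift}
    \int_0^{\bar t}B\dd t
    =\theta I\int_0^{\bar t}\!\!\int h\Delta\varphi\dd y\dd t+O(aW^{-4}).
  \end{align}

  \emph{Step 3: The drift for $\ell\le W^{255}$.}
  We linearize the hyperbolic tangent at $u$. Together with
  Lemma~\ref{lem:shape} and \eqref{eq:taylor}, this gives
  \begin{align*}
    B=\langle\sigma-q,\cL(\varphi u')\rangle+O(s^2)
    =\theta I\int h\Delta\varphi\dd y
    +O\big(s^2+\eta_0[\varphi]_2+s[\varphi]_3\big).
  \end{align*}
  As $s^2r^2\le aW^{-9}$, \eqref{eq:drift} follows from \eqref{eq:integrals}.

  \emph{Step 4: The drift for $\ell>W^{255}$.}
  Let $\tau$ be the process in the same cone with offset $2\rho$ and without
  field, started at time $-2\ell^2$ from its Gibbs measure. It uses the same
  clocks as $\sigma$, but the marks $-\zeta$ at the sites with $z<0$.
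  Lemma~\ref{lem:pin} at the scale $\ell/W$ shows that its local field $H^\tau$
  is at least $u_\beta/2$ in the cone for $t\ge-\ell^2$. By
  Lemmas~\ref{lem:bulk} and~\ref{lem:noise},
  $|H^\tau-u_\beta|+\|\tau-m_\beta\|_x\le C\delta$ for $t\ge-W$,
  $|y|\le2\rho/3$ and $|z|\le9W$.

  On $V=\{|y|<2\rho/3,\ W<z<8W\}$, both external fields vanish and both local
  fields exceed $u_0$. We apply Lemma~\ref{lem:order} from time $-W$ on, in
  both directions. We do the same on the mirror image of $V$ for $\sigma$ and
  $-\tau$, which use the same marks there. It follows that the assumptions of
  Lemma~\ref{lem:stress} hold for all $t\in[0,2r^2]$.

  We have $B=Z(\sigma)-Y(\sigma)$, where
  \begin{align*}
    Z(\sigma)=\frac1N\sum_x\big(\Gamma(H_x)\,\xi\cdot\nabla H
    -\xi\cdot\nabla u\big)(\sigma_x-\tanh H_x).
  \end{align*}
  Lemmas~\ref{lem:virial} and~\ref{lem:stress} thus yield
  \begin{align*}
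    B=\theta I\int h\Delta\varphi\dd y+Z(\sigma)-Y(\tau)
    +O\big(\eta_0W^2[\varphi]_2+s[\varphi]_3+L^{-10}\big).
  \end{align*}
  By \eqref{eq:integrals}, it remains to show that the time integrals of
  $Z(\sigma)$ and $Y(\tau)$ are at most $\eta_0$ in modulus.

  Both are sums of the form considered in Lemma~\ref{lem:KV}. On our event,
  $|\nabla H-\nabla u|+|\nabla H^\tau|\le Cs$ on the support of $\xi$. Their
  coefficients are therefore bounded by $c_x=Cs|\xi(x)|/N$. We truncate the
  coefficients at these levels for all configurations. This changes nothing on
  our event, and the coefficient at $x$ remains independent of the spin at $x$.
  We have $\int\sum_xc_x^2\dd t\le Cs^2W^4/N$. For a stationary process without
  field, Lemma~\ref{lem:KV} hence bounds the probability of exceeding $\eta_0$
  by $2\exp(-cNW^{-54})$. This settles the case of $\tau$.

  The law of $\sigma$ has a density with respect to that of the stationary
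  process. It is a product of one likelihood ratio for each update. As $H$ is
  bounded, each ratio has a conditional second moment of at most $1+Cf^2$. The
  second moment of the density is therefore at most
  \begin{align}\label{eq:girsanov}
    \exp\big(CN\rho^2Wr^2f_0^2\big)=\exp\big(CNW^{11}a^2\big)
    =\exp\big(CNW^{-269}\big).
  \end{align}
  By the Cauchy--Schwarz inequality, the exceptional event for $\sigma$ is
  negligible as well. This proves \eqref{eq:drift}.

  \emph{Step 5: Conclusion.}
  Combining the previous steps and using $sf_0r^2=sW^4a\le\eta_0$, we obtain
  \begin{align*}
    \Big[\int\varphi h\dd y\Big]_0^{\bar t}
    =\int_0^{\bar t}\!\!\int\big(h(\partial_t\varphi+\theta\Delta\varphi)
    +\mu\varphi g\big)\dd y\dd t+O(aW^{-4}).
  \end{align*}
  The function $\bar h$ satisfies the same identity without error, and it has
  the same initial values on the support of $\varphi$. Hence
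  $\int\varphi(h-P)\dd y=O(aW^{-4})$ at time $\bar t$. At that time, $\varphi$
  is a Gaussian density of width $CW^{12}$ up to a negligible error. The last
  bound of Lemma~\ref{lem:shape} and $|\nabla P|\le Wa/r$ now give
  $h(\bar t,\bar y)=P(\bar t,\bar y)+O(aW^{-4})$.

  We take a union bound over $\bar y\in\Z^2$ and over a grid of times $\bar t$
  with spacing at most $\eta_0$. The events from Lemma~\ref{lem:pin} do not
  depend on these parameters. Lemma~\ref{lem:shape} and
  $|\partial_t\tilde H|\le C$ then yield $H=u(z+P)+O(aW^{-4})$ on the whole
  set.
\end{proof}

\section{Stability and convergence}\label{sec:conv}

We are now ready for the main results. Theorem~\ref{thm:stab} closes the
induction and shows that barriers are not crossed on any admissible scale.
From it, we deduce the convergence to the level set flow in
Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:stab}
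  Let Assumptions~\ref{ass:J} and~\ref{ass:L} be fulfilled and let $A\ge1$.
  Then there are $c,C>0$ such that $p(\ell,A)\le Ce^{-cW}$ for all large $R$
  and all $W^{250}\le\ell\le\lambda$.
\end{theorem}

\begin{proof}
  Constants may depend on $A$. It suffices to prove that
  \begin{align}\label{eq:recursion}
    p(\ell,A)\le L^C\big(e^{-cW}+p^-(\ell)\big).
  \end{align}
  Indeed, we can then iterate \eqref{eq:recursion} with $A=A_0$. The recursion
  ends after at most $\log L$ steps. By \eqref{eq:logL}, it gives
  $p(\ell,A)\le\exp(CW^{2/3}-cW)$.

  Suppose that a compatible process crosses a barrier $d$. Let $t^*$ be the
  first time at which $H\le u(d)-\eta$ at some point $x^*$. By
  \eqref{eq:layer}, we have $t^*>W^3$ and $\dist(x^*,U^c)>2r$. Moreover,
  \begin{align}\label{eq:before}
    H>u(d)-\eta\quad\text{on }Q\cap\{t<t^*\}.
  \end{align}
  We fix a constant $z_0$ with $u(z_0-A-1)>u_0$.

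  \emph{Step 1: The crossing happens at the front.}
  Assume that $|d(t^*,x^*)|\ge z_0$. On $[t^*-W,t^*)\times B(x^*,1)$,
  \eqref{eq:before} and compatibility give
  \begin{align*}
    M\ge\tanh(u(d)-\eta)\ge q(d)-\kappa\eta/\beta.
  \end{align*}
  For these times, the bounds on $d$ and the decay of $q'$ imply that
  $\beta J*q(d)$ at $x^*$ equals $u(d(t^*,x^*))+O(W/\ell)$. Integrating
  \eqref{eq:Htilde}, we obtain $H\ge u(d)-\kappa\eta-C(\eps+W/\ell)$ at
  $(t^*,x^*)$. This is a contradiction, since $\kappa<1$. Hence
  $|d(t^*,x^*)|<z_0$.

  \emph{Step 2: A margin near frozen spins.}
  Let $D$ be a cone. We claim that
  \begin{align}\label{eq:margin}
    H>u(d+2a)-\eta
  \end{align}
  at every $(t_1,x_1)$ with $t_1\le t^*$, $|d|\le z_0+1$,
  $\dist(x_1,U^c)\ge r/2$ and $\dist(x_1,D^c)\le W$. By \eqref{eq:layer}, we
  may assume that $t_1>W^3$.

  Choose a frame whose axis is $\nu(t_1,x_1)$ and in which
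  $x_1=(0,d(t_1,x_1))$. Then $d=z+O(W^3/\ell)$ within distance $CW$ of $x_1$,
  for times in $[t_1-W^3,t_1]$. Every point of $D^c$ lies in a half-space
  contained in $D^c$ whose normal makes the angle $\pi/4$ with the axis of the
  cone. By compatibility, the $y$-component of this unit normal in the new
  frame has length at least $1/3$. After a rotation in $y$, the set
  $\{y_1\ge C_3W-1,\ |z|\le W+2\}$ is therefore frozen for some constant $C_3$.

  We put $\varsigma=C_3W-y_1$, $X=10C_3W$ and
  \begin{align*}
    \Theta=\frac{c_1(t-t_1)+(X-\varsigma)^2-y_2^2/2-1}{X^2},\qquad
    w=4a\Theta u',\qquad E=(u+w-\tilde H)_+.
  \end{align*}
  We consider these functions for $t_1-X^2/c_1\le t\le t_1$, on the box
  $\Omega=\{0<\varsigma<X,\ |y_2|<2X,\ |z|<W\}$ and within distance one of it.
  There, $-C\le\Theta\le5/4$ and $E\le Ca$. Since $\Delta\Theta=X^{-2}$ and
  $k\ge c_1u'$, \eqref{eq:taylor} gives $\partial_tw\le\cL w$.

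  At the initial time and outside $\Omega$, we have $E\le C\eta$. For
  $\varsigma\le0$, this holds because only frozen spins contribute to $H$, and
  these are at least $q(d+6a)$. At the other points, $\Theta\le0$ or
  $|z|\ge W$, and \eqref{eq:before} applies. At free and frozen points alike,
  \begin{align*}
    q+(1-q^2)w-M\le(1-q^2)E+C(a^2+\eps).
  \end{align*}
  With \eqref{eq:Htilde}, this shows that
  $\partial_t(E\mathbf 1_\Omega)\le\cL(E\mathbf 1_\Omega)+C\eta$. By
  Lemma~\ref{lem:linear}~(i), $E\le C\eta W^2=Ca/W$. As
  $\Theta(t_1,x_1)\ge3/4$, we get $H\ge u+3au'-Ca/W$ at $(t_1,x_1)$. This
  implies \eqref{eq:margin}. In particular, $\dist(x^*,D^c)>W$.

  \emph{Step 3: Comparison processes.}
  Consider a point $(t_0,x_0)\in Q$ with integer coordinates, at which
  $|d|\le z_0+2A$ and $\dist(x_0,U^c)\ge2r-1$. Choose a frame with axis
  $\nu(t_0,x_0)$ in which $x_0=(0,d(t_0,x_0))$. With derivatives taken at
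  $(t_0,x_0)$, we put
  \begin{align*}
    P_0=(t-t_0)\partial_td+\tfrac12\nabla^2d(y,y),\qquad
    P=P_0+c_A\frac{t-t_0+r^2/2-|y|^2}{\ell},
  \end{align*}
  where $c_A=1/(2A(1+4\theta))$. Let $\mathcal W$ be the window of points with
  $\max\{0,t_0-r^2\}\le t\le t_0$, $|y|<r$ and $|z|<W$. On $\mathcal W$,
  Taylor's formula gives $|d-z-P_0|\le CWr/\ell\le\eta$. Moreover,
  $P\le P_0+a/2$ and $\partial_tP-\theta\Delta P\le-1/(2A\ell)$.

  We cut off $P$ for $r\le|y|\le2r$ and apply Lemma~\ref{lem:control} on the
  time interval $[t_0-2r^2,t_0]$. This gives a process $\sigma'$ that uses the
  same clocks and marks as $\sigma$ and satisfies
  \begin{align*}
    |H'-u(z+P)|\le\eta,\qquad f'\le-\frac1{2A\mu\ell}\le f
    \qquad\text{on }\mathcal W.
  \end{align*}
  We then apply Lemma~\ref{lem:order} with
  $\Sigma=\mathcal W\cap\{x\in D\}$. We do all this for each of the at most
  $L^C$ points $(t_0,x_0)$. The total probability of the exceptional events is
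  bounded by the right-hand side of \eqref{eq:recursion}. It remains to derive
  a contradiction when none of them occurs.

  \emph{Step 4: Conclusion.}
  Let $t_0=\lceil t^*\rceil$ and let $x_0$ be an integer point nearest to
  $x^*$. By Step~1, this is one of the points from Step~3. We check that all
  sites in $\Sigma\setminus\Sigma^\circ$ are safe before $t^*$. For $z\ge z_0$,
  we have $H\ge u_0$ by \eqref{eq:before}. For $z\le-z_0$, we have
  $H'\le-u_0$. For $|z|<z_0$, the derivative $u'$ is bounded from below, and
  there are two cases.

  If $|y|\ge r-W/2$ or $t\le t_0-r^2+W/2$, then $P\le P_0-c_Aa/3$, and
  \eqref{eq:before} gives $H'\le H-ca$. Otherwise, $t\le W/2$ or
  $\dist(x,D^c)\le W/2$. Then \eqref{eq:layer} or \eqref{eq:margin} applies,
  while $H'\le u(d+a)+\eta$. Again $H'\le H-ca$.

  Hence $\sigma'\le\sigma$ on $\Sigma^\circ$ up to and including the time
  $t^*$. As $t^*>W^3$ and $\dist(x^*,D^c)>W$, the set $\Sigma^\circ$ contains
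  $\{t^*\}\times B(x^*,1)$. At $(t^*,x^*)$, we have $P\ge P_0+c_Aa/3$, and
  therefore
  \begin{align*}
    H\ge H'\ge u(z+P)-\eta>u(d)-\eta.
  \end{align*}
  This contradicts the choice of $(t^*,x^*)$ and proves \eqref{eq:recursion}.
\end{proof}

Let $v$ be the unique continuous viscosity solution \cite{CGG, EvansSpruck} of
the level set equation
\begin{align}\label{eq:mcf}
  \partial_tv=\theta\Big(\Delta v
  -\frac{\nabla^2v(\nabla v,\nabla v)}{|\nabla v|^2}\Big)
  \quad\text{in }(0,\infty)\times\T^3,\qquad v(0,\cdot)=m_0.
\end{align}

\begin{theorem}\label{thm:main}
  Let Assumptions~\ref{ass:J}--\ref{ass:init} be fulfilled, and realize the
  systems for the different values of $R$ on one probability space in any way.
  Then almost surely, as $R\to\infty$,
  \begin{align*}
    \big(J*\sigma(\lambda^2t)\big)(\lambda x)\longrightarrow
    m_\beta\sgn v(t,x)
  \end{align*}
  locally uniformly on $\{(t,x):t>0,\ v(t,x)\ne0\}$.
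\end{theorem}

\begin{proof}
  Negligible probabilities are summable in $R$. By the Borel--Cantelli lemma,
  we may ignore any countable family of sequences of negligible events. In
  particular, Lemma~\ref{lem:bulk} applies for all large $R$, and Hoeffding's
  inequality shows that $H(0,\lambda x)\to\beta m_0(x)$ uniformly.

  Let $O\subset(0,\infty)\times\T^3$ be the open set of points that have a
  neighborhood on which $H(\lambda^2t,\lambda x)\ge u_\beta/2$ for all large
  $R$. By Lemma~\ref{lem:bulk}, $H=u_\beta+O(\delta)$ on compact subsets of
  $O$. By the spin-flip symmetry, it suffices to show that $O$ contains all
  points with $t>0$ and $v>0$.

  \emph{Step 1: An inclusion principle.}
  Let $Q_0=[t_0,t_1]\times\overline{U_0}$, where $U_0$ is a ball of radius less
  than $1/2$. Let $\Phi$ be smooth near $Q_0$. Assume that on
  $\{\Phi=0\}\cap Q_0$ we have $\nabla\Phi\ne0$ and that $\Phi$ satisfies the
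  equation in \eqref{eq:mcf} with ``$<$'' there. If $t_0>0$, assume that all
  points of the parabolic boundary with $\Phi\ge0$ lie in $O$. If $t_0=0$,
  assume that $\Phi<0$ on the lateral boundary and that $m_0>0$ on
  $\{\Phi(0,\cdot)\ge0\}$. We claim that all interior points of $Q_0$ with
  $\Phi>0$ lie in $O$.

  The assumptions are stable under small perturbations. It is thus enough to
  treat the countably many rational cylinders and polynomials $\Phi$ with
  rational coefficients. Put
  \begin{align*}
    \bar d=\frac{\Phi}{(|\nabla\Phi|^2+\Phi^2)^{1/2}},\qquad
    d(t,x)=\lambda\,\bar d(t_0+t/\lambda^2,x/\lambda).
  \end{align*}
  On its zero set, $\bar d$ has a unit gradient and satisfies the same strict
  inequality as $\Phi$. By compactness, $d$ is a $(\lambda,A)$-barrier with
  $T=\lfloor\lambda^2(t_1-t_0)\rfloor$ and with $A$ independent of $R$. We let
  it start at the time $\lambda^2t_0+W$ of the process.

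  We verify \eqref{eq:layer} for large $R$. If $c$ is small, the points of the
  layer with $\bar d\ge-c$ correspond to a compact subset of $O$ when $t_0>0$.
  When $t_0=0$, they correspond to times in $[W,W+W^3]$ and to a compact subset
  of $\{m_0>0\}$. In both cases, Lemma~\ref{lem:bulk}~(ii) gives
  $H\ge u_\beta-C\delta$. At the points with $\bar d<-c$,
  Lemma~\ref{lem:bulk}~(i) is sufficient. Theorem~\ref{thm:stab} now yields
  $H>u(d)-\eta$ for all large $R$, which proves the claim.

  \emph{Step 2: The function $\mathbf 1_O$ is a supersolution.}
  Let $\phi$ be smooth and let $\mathbf 1_O-\phi$ have a local minimum at
  $(t_0,x_0)$. By \cite[Proposition~2.2]{BarlesGeorgelin}, we only need to
  verify the supersolution inequality when $\nabla\phi\ne0$, and the inequality
  $\partial_t\phi\ge0$ when $\nabla\phi=0$ and $\nabla^2\phi=0$. This is clear
  if $(t_0,x_0)\in O$, since $O$ is open. Otherwise, we normalize
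  $\phi(t_0,x_0)=0$, so that $\{\phi>0\}\subset O$ near this point.

  If $\nabla\phi\ne0$ and the inequality fails, we apply Step~1 to
  $\Phi=\phi-|x-x_0|^4-(t-t_0)^2+\eps_1$ on a small cylinder centered at
  $(t_0,x_0)$, with a sufficiently small $\eps_1>0$. If $\nabla\phi=0$,
  $\nabla^2\phi=0$ and $\partial_t\phi<0$, we use
  \begin{align*}
    \Phi=(4\theta+1)(t_0+\eps_1-t)-|x-x_0|^2,\qquad
    t_0-\eps_1\le t\le t_0+\eps_1/2,
  \end{align*}
  on a ball that contains $\{\Phi\ge0\}$ in its interior. For small $\eps_1$,
  Taylor's formula shows that $\phi>0$ on $\{\Phi\ge0\}$ at the initial time.
  In both cases, we arrive at the contradiction $(t_0,x_0)\in O$.

  \emph{Step 3: Comparison.}
  If $m_0(x_0)>0$, we apply Step~1 with $t_0=0$ to
  $\Phi=\eps_1-|x-x_0|^2-(4\theta+1)t$ on a short time interval. It follows
  that the lower semicontinuous extension of $\mathbf 1_O$ to $t=0$ is at least
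  $\mathbf 1_{\{m_0>0\}}\ge m_0$. The comparison principle for semicontinuous
  sub- and supersolutions of \eqref{eq:mcf}, see \cite{CGG}, gives
  $v\le\mathbf 1_O$. This finishes the proof.
\end{proof}

\begin{remark}
  Theorem~\ref{thm:main} contains the Lifshitz law with its constant. Let $m_0$
  be negative in an open ball of radius $\varrho<1/2$ and positive outside its
  closure. The zero set of $v$ is then the sphere of radius
  $(\varrho^2-4\theta t)^{1/2}$, and $v>0$ after this sphere has vanished.
  Hence the last time in $[0,\lambda^2/\theta]$ at which $J*\sigma$ is
  non-positive somewhere is almost surely
  \begin{align*}
    \Big(\frac{\varrho^2}{4\theta}+o(1)\Big)\frac{L^2}{R^2}.
  \end{align*}
\end{remark}

\begin{remark}
  The dimension matters in two places. The last integral in
  \eqref{eq:integrals} grows only logarithmically in $r$, whereas it would grow
  like a power of $r$ in two dimensions. The cost \eqref{eq:girsanov} of moving
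  the interface does not depend on $r$, whereas it would grow like a power of
  $r$ in four or more dimensions. We make no claim about these cases.
\end{remark}

\appendix
\section{Auxiliary results}\label{sec:appendix}

This appendix contains the estimates for the linearized equation and for
reversible dynamics that were used above.

\begin{lemma}\label{lem:linear}
  The operator $\cL$ has the following properties on $\R^3$.
  \begin{enumerate}
    \item[(i)] The kernel of $e^{t\cL}$ is nonnegative and has mass at most
    $C$. Its mass at distances larger than $j\in\mathbb{N}$ is at most
    $\sum_{i\ge j}(\beta t)^i/i!$.
    \item[(ii)] If $w$ is continuous and $|w|\le1$, there is a function
    $\hat h(y)$ with $|\hat h|\le C$ and $|\nabla\hat h|\le CW^{-26}$ such that
    $|e^{t\cL}w-\hat hu'|\le CW^{-25}$ for $W\le t-W^{52}\le2W$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The operator $\cL+1$ is positive, has range one and has norm at most $\beta$.
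  The function $e^{t\cL}1$ is bounded by \eqref{eq:gap}. This proves (i).

  For (ii), let $\psi(y)$ be a smooth probability density with small support
  around the origin and finite Fisher information. Let $\cB$ be the convolution
  with $c\,\psi(y)\mathbf 1_{\{|z|\le1/2\}}$, where $c$ is so small that
  $\cL+1-\cB$ is positive. We expand $e^{t\cL}=\sum_jT_j$ in a Dyson series
  around $\cL-\cB$, where $T_j$ contains $j$ factors $\cB$. All operators
  commute with translations in $y$. Hence $T_j$ is the composition of the
  convolution with $\psi^{*j}$ and a positive operator that maps $1$ to $T_j1$.
  The logarithmic gradient of $\psi^{*j}$ is a conditional expectation of an
  average of $j$ independent centered variables, so
  $\|\nabla\psi^{*j}\|_{L^1}\le Cj^{-1/2}$. Therefore
  $|\nabla_yT_jw|\le Cj^{-1/2}T_j1$ for $j\ge1$.

  We have $\cL1\le-c$ for large $|z|$, $\cL u'=0$ and $\cB u'>0$. For a large
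  $K$, it follows that $(\cL-\cB/2)(1+Ku')\le-c(1+Ku')$. Thus
  \begin{align*}
    \sum_j2^{-j}T_j1=e^{t(\cL-\cB/2)}1\le Ce^{-ct},
  \end{align*}
  and the terms with $j\le c't$ are exponentially small in $t$. For $t=W^{52}$,
  we conclude that $e^{t\cL}w$ differs negligibly from a function $w_1$ with
  $|w_1|\le C$ and $|\nabla_yw_1|\le CW^{-26}$.

  For $t'\in[W,2W]$, the kernel of $e^{t'\cL}$ has a first moment of at most
  $CW$ by (i). When evaluating $e^{t'\cL}w_1$ at $(y,z)$, we may therefore
  replace $w_1$ by the function $w_1(y,\cdot)$ of the last variable, with an
  error $CW^{-25}$. Now \eqref{eq:gap} gives the claim with
  $\hat h(y)=I^{-1}\int w_1(y,z)q'(z)\dd z$.
\end{proof}

The last lemma is an exponential form of the Kipnis--Varadhan estimate
\cite{KipnisVaradhan}.

\begin{lemma}\label{lem:KV}
  Let a process with $f=0$ start from its Gibbs measure $\pi$. Let
  $Z=\sum_xb_x(t,\sigma)(\sigma_x-\tanh H_x)$ be a sum over free sites, where
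  $b_x$ does not depend on $\sigma_x$ and $|b_x|\le c_x(t)$. Then for
  $\vartheta>0$,
  \begin{align*}
    \P\Big(\Big|\int_0^TZ\dd t\Big|\ge\vartheta\Big)
    \le2\exp\Big(-\frac{\vartheta^2}{4\int_0^T\sum_xc_x^2\dd t}\Big).
  \end{align*}
\end{lemma}

\begin{proof}
  Let the index $x$ denote conditioning under $\pi$ on all spins except
  $\sigma_x$. The Dirichlet form of the dynamics is
  $\mathcal E(F)=\sum_x\E_\pi\Var_xF$. By the Feynman--Kac bound
  \cite[Appendix~1, Lemma~7.2]{KipnisLandim},
  \begin{align*}
    \log\E\exp\Big(\int_0^TZ\dd t\Big)\le\int_0^T\sup_{\E_\pi F^2=1}
    \big(\E_\pi[ZF^2]-\mathcal E(F)\big)\dd t.
  \end{align*}
  Let $F_\pm$ be the values of $F$ for $\sigma_x=\pm1$, and $\pi_\pm$ their
  conditional probabilities. Then $\Var_xF=\pi_+\pi_-(F_+-F_-)^2$ and
  $\pi_+\pi_-(F_++F_-)^2\le\E_xF^2$, so that
  \begin{align*}
    |\Cov_x(\sigma_x,F^2)|=2\pi_+\pi_-|F_+^2-F_-^2|
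    \le2(\Var_xF)^{1/2}(\E_xF^2)^{1/2}.
  \end{align*}
  Since $\E_\pi[ZF^2]=\sum_x\E_\pi[b_x\Cov_x(\sigma_x,F^2)]$, Young's
  inequality bounds the supremum by $\sum_xc_x^2$. We apply this to multiples
  of $Z$ and optimize in the exponential Chebyshev inequality.
\end{proof}

\end{document}
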